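\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\pl}{\partial}
\newcommand{\plb}{\bar\partial}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}

\begin{document}
\title{A short proof of the $L^2$--Stokes and Hodge theorems\\
for varieties with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a complex projective variety of dimension $n$ with isolated
singularities. Grieser and Lesch proved that, away from the middle degrees,
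the regular part of $V$ satisfies the $L^2$--Stokes theorem and a Hodge
theorem for operators, and that its Laplacians are discrete. We give a short
proof which starts from the K\"ahler identities and uses a single estimate, a
Hardy inequality for compactly supported forms. By an additional argument we
then obtain the $L^2$--Stokes theorem in the two remaining degrees.
\end{abstract}

\tableofcontents

\section{Introduction}

Hodge theory on a compact K\"ahler manifold rests on integration by parts.
The regular part of a singular variety is incomplete, so integration by
parts may produce a contribution from the singular set. This is a basic
obstacle in the program of Cheeger, Goresky and MacPherson \cite{CGM} to
extend the K\"ahler package to $L^2$--cohomology. For conical metrics it can
be handled by separation of variables \cite{Che,BL2}, but the metric of a
variety is in general not conical, even near an isolated singularity.

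Let $V\subset\CP^N$ be a variety of complex dimension $n$ with isolated
singularities. We give $M=V\setminus\sing V$ the restriction of an arbitrary
K\"ahler metric on $\CP^N$. Write $\Omega^k_0$ for the smooth complex
$k$--forms of compact support in $M$. If $D$ is a differential operator on
such forms, with formal adjoint $D^t$, then $D_{\min}$ is its closure in
$L^2$ and $D_{\max}=(D^t)^*$. The \emph{$L^2$--Stokes theorem} in degree $k$
is the statement $d_{k,\max}=d_{k,\min}$. The Laplacians of $d$ and $\pl$ on
compactly supported forms are denoted by $\Delta_k$ and $\Delta_{p,q,\pl}$,
and a superscript $\cF$ indicates the Friedrichs extension.

The purpose of this note is to give a simple proof of the main theorem of
Grieser and Lesch \cite[Thm.~1.2]{GL}, together with their discreteness
theorem \cite[Thm.~1.3]{GL}.

\begin{theorem}[Grieser--Lesch]\label{main}
One has
\begin{align}
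d_{k,\max}&=d_{k,\min}, && k\ne n-1,n,\label{stokes}\\
\pl_{p,q,\max}&=\pl_{p,q,\min}, && p+q\ne n-1,n.\label{dolb}
\end{align}
If $|k-n|\ge2$, then
\begin{equation}\label{hodge}
\begin{split}
d_{k-1,\min}d^t_{k-1,\min}&+d^t_{k,\min}d_{k,\min}
 =\Delta_k^{\cF}=2\bigoplus_{p+q=k}\Delta^{\cF}_{p,q,\pl}\\
&=2\bigoplus_{p+q=k}\bigl(\pl_{p-1,q,\min}\pl^t_{p-1,q,\min}
   +\pl^t_{p,q,\min}\pl_{p,q,\min}\bigr),
\end{split}
\end{equation}
and this operator is discrete, i.e.\ it has compact resolvent.
\end{theorem}

The proof in \cite{GL} combines results of Br\"uning and Lesch \cite{BL2}
with a decay theorem of Pardon and Stern \cite[Prop.~2.27]{PS}: a form $u$ of
degree at most $n-2$ in the maximal domain of $d+d^t$, or of its Dolbeault
analogue, satisfies $u/r\in L^2$, where $r$ is the distance to $\sing V$.
The analytic difficulty lies in that theorem. Since $u$ has no decay to begin
with, Pardon and Stern gain powers of $\log(1/r)$ by induction and then sum
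an infinite series of weighted estimates (see \cite[Prop.~2.21]{PS}).

We do not estimate forms in these maximal domains at all. We prove
\begin{equation}\label{hardy}
\|v/r\|^2\le(\Delta v,v)+C\|v\|^2,\qquad v\in\Omega_0^k,
\end{equation}
for $|k-n|\ge 2$. As $v$ has compact support, this takes one integration by
parts, with the weight $\log r$. The point is that the coefficient of
$(\Delta v,v)$ equals $1$, which is just enough to make $\Delta_k$
\emph{essentially self--adjoint}. Then there is only one self--adjoint
Laplacian in degree $k$, and \eqref{stokes}--\eqref{hodge} follow formally,
for $d$ and $\pl$ at the same time.

Both tools have a history. The integration by parts (Lemma~\ref{DF}) is the
computation of Donnelly and Fefferman \cite{DF}, and it is also the starting
point of Pardon and Stern \cite[Prop.~2.13]{PS}. Among their conclusions is a
close relative of essential self--adjointness: for $|k-n|\ge2$ the $L^2$
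solutions of $\Delta u=0$ are closed and coclosed. Deducing essential
self--adjointness from a Hardy inequality and Agmon's identity \cite{Agm} is
a method from the theory of Schr\"odinger operators; see Nenciu and Nenciu
\cite{NN}, and Prandi, Rizzi and Seri \cite{PRS} for incomplete manifolds.
Our contribution is to observe that the constants in the two tools match. We
prove both in the form needed, and assume only textbook facts about K\"ahler
metrics, elliptic operators and Hilbert spaces.

Grieser and Lesch expected \eqref{stokes} to hold for every $k$, and the
first equality in \eqref{hodge} for every $k\neq n$. They pointed out that
the K\"ahler package would follow by \cite[Thm.~5.8]{BL2}. With one further
idea our method confirms their expectation.

\begin{theorem}\label{all}
One has $d_{k,\max}=d_{k,\min}$ for all $k$. For all $k\ne n$ the operator
$\Delta_k^{\cF}$ is discrete and equals
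$d_{k-1,\min}d^t_{k-1,\min}+d^t_{k,\min}d_{k,\min}$.
\end{theorem}

We know of no earlier proof of the $L^2$--Stokes theorem in this generality.
For curves see \cite{BL2}. The cohomologies of $d_{\max}$ and $d_{\min}$ are
known to agree by Ohsawa's work \cite{Ohs} (cf.\ \cite[\S1]{PS}), and related
compactness results for the $\plb$--Neumann operator are proved in \cite{OR}.

Section~\ref{sec2} contains two general facts about Riemannian manifolds. In
Section~\ref{sec3} we establish \eqref{hardy} and complete the proof of
Theorem~\ref{main}. Section~\ref{sec4} serves only to prove
Theorem~\ref{all}.

\section{Self--adjointness and the $L^2$--Stokes theorem}\label{sec2}

In this section $M$ is any Riemannian manifold. Differential operators
without subscript act on distributions. Since $\Delta_k\ge0$, it is
essentially self--adjoint if and only if $(\Delta+\lambda)u=0$ has no nonzero
$L^2$ solution of degree $k$ for one, and then for every, $\lambda>0$
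\cite[Sec.~X.1]{RS}. In that case $\Delta_k^{\cF}$ is the closure of
$\Delta_k$.

We first record what essential self--adjointness implies. Similar statements
appear in \cite[Sec.~3]{BL2} and \cite[Sec.~2]{GL}.

\begin{lemma}\label{formal}
If $\Delta_k$ is essentially self--adjoint, then $d_{j,\max}=d_{j,\min}$ for
$j=k-1,k$, and
\[
\Delta_k^{\cF}=d_{k-1,\min}d^t_{k-1,\min}+d^t_{k,\min}d_{k,\min}.
\]
On a Hermitian manifold the same holds for each complex
$(\Omega_0^{*,q},\pl)$ and its Laplacians.
\end{lemma}

\begin{proof}
Let $u\in\dom(d_{k,\max})$ be orthogonal to $\Omega_0^k$ in the graph inner
product, i.e.\ $u=-d^tdu$. Then $d^tu=0$, so $(\Delta+1)u=0$, so $u=0$. Hence
$d_{k,\max}=d_{k,\min}$. Exchanging $d$ and $d^t$ gives
$d^t_{k-1,\max}=d^t_{k-1,\min}$, and taking adjoints gives the case $j=k-1$.

The right hand side of the last assertion is a symmetric extension of
$\Delta_k$. It extends the closure of $\Delta_k$, because for
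$v\in\Omega^k_0$
\[
\|dv\|^2+\|d^tv\|^2=(\Delta v,v),\qquad
\|d^tdv\|^2+\|dd^tv\|^2=\|\Delta v\|^2 .
\]
That closure is self--adjoint, so it has no proper symmetric extension. We
have used only $d^2=0$, so the proof applies to $\pl$ as well.
\end{proof}

Now let $r:M\to(0,1]$ be a smooth function such that
\begin{equation}\label{r1}
\{r\ge\eps\}\text{ is compact for all }\eps>0,\qquad |dr|^2\le1+Cr^2.
\end{equation}
We also fix a smooth $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,1]$ and
$\theta=1$ on $[2,\infty)$.

\begin{prop}\label{criterion}
If \eqref{hardy} holds in degree $k$, then $\Delta_k$ is essentially
self--adjoint and $\Delta_k^{\cF}$ is discrete.
\end{prop}

\begin{proof}
Take the same $C>0$ in \eqref{hardy} and \eqref{r1}, and let $\lambda>2C$.
Suppose that $u\in L^2$ and $(\Delta+\lambda)u=0$. By ellipticity $u$ is
smooth. For real $\phi\in C_0^\infty(M)$ the relation
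$[[\Delta,\phi],\phi]=-2|d\phi|^2$ gives Agmon's identity
$((\Delta+\lambda)(\phi u),\phi u)=\|\,|d\phi|\,u\|^2$. So, by \eqref{hardy},
\[
\|\phi u/r\|^2+(\lambda-C)\|\phi u\|^2\le\|\,|d\phi|\,u\|^2 .
\]
Choose $\phi=\int_0^r\theta(s/\eps)\,ds$. Then $|d\phi|\le|dr|$,
$0\le\phi\le r$, and $\phi\to r$ as $\eps\to0$. In the limit
\[
\|u\|^2+(\lambda-C)\|ru\|^2\le\|u\|^2+C\|ru\|^2 ,
\]
whence $u=0$.

Discreteness follows as in \cite[Sec.~3]{GL}. Consider the $v\in\Omega_0^k$
with $(\Delta v,v)+\|v\|^2\le1$. Their restrictions to $\{r\ge\eps\}$ form a
precompact set in $L^2$, by G\aa rding's inequality and Rellich's lemma.
Their norms on $\{r<\eps\}$ tend to zero uniformly as $\eps\to0$, by
\eqref{hardy}. Thus the form domain of $\Delta_k^{\cF}$ embeds compactly in
$L^2$.
\end{proof}

\section{Varieties with isolated singularities}\label{sec3}

From now on $M=V\setminus\sing V$. Let $\omega$ be its K\"ahler form,
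$L=\omega\wedge{}$ and $\Lambda=L^*$. We write $\{A,B\}=AB+BA$, and allow $C$
to change from line to line. The K\"ahler identities \cite[Ch.~0, \S7]{GH}
are
\begin{equation}\label{kahler}
[\Lambda,\pl]=i\plb^t,\quad [\Lambda,\plb]=-i\pl^t,\quad
\Delta=2\{\pl,\pl^t\}=2\{\plb,\plb^t\},
\end{equation}
and $[L,\Lambda]=k-n$ on $k$--forms. To a smooth real function $f$ we attach
the bundle maps
\[
a=\pl f\wedge{},\qquad b=\plb f\wedge{},\qquad
H_f=[\,i\pl\plb f\wedge{},\Lambda\,].
\]
The last one is self--adjoint, and $\{a,a^*\}=\{b,b^*\}=\frac12|df|^2$.
Commuting the first two identities in \eqref{kahler} with $f$ gives
$[\Lambda,a]=-ib^*$ and $[\Lambda,b]=ia^*$. Hence
\begin{equation}\label{rankone}
[iab,\Lambda]=aa^*-b^*b .
\end{equation}
Both $aa^*$ and $b^*b$ lie between $0$ and $\frac12|df|^2$, so the norm of
\eqref{rankone} is at most $\frac12|df|^2$.

\begin{lemma}\label{DF}
For $v\in\Omega_0^k$ one has
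$\;2\,|(H_fv,v)|\le(\Delta v,v)+\|\,|df|\,v\|^2$.
\end{lemma}

\begin{proof}
Since $i\pl\plb f\wedge{}=-i\{\plb,a\}$, we have
$H_f=i[\Lambda,\{\plb,a\}]=\{\pl^t,a\}+\{\plb,b^*\}$. Therefore
\begin{equation}\label{parts}
(H_fv,v)=(av,\pl v)+(\pl^tv,a^*v)+(b^*v,\plb^tv)+(\plb v,bv).
\end{equation}
Apply $2|(x,y)|\le\|x\|^2+\|y\|^2$ to each term. The four squares containing
derivatives of $v$ add up to $(\Delta v,v)$, and the other four to
$\|\,|df|\,v\|^2$.
\end{proof}

A K\"ahler metric osculates the Euclidean metric to second order
\cite[Ch.~0, \S7]{GH}. That is, each singular point of $V$ is the origin of
holomorphic coordinates $z$ on $\CP^N$ in which the ambient K\"ahler form is
$\frac i2\pl\plb|z|^2+O(|z|^2)$. Choose a smooth $r:M\to(0,1]$ which equals
$|z|$ near each singular point. Restriction to $M$ does not increase the norm
of a form. So $r$ satisfies \eqref{r1} and
\begin{equation}\label{r2}
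\bigl|\tfrac i2\pl\plb r^2-\omega\bigr|\le Cr^2 .
\end{equation}
Nothing else about $V$ will be used.

\begin{lemma}\label{levi}
Let $f=F(\log r)$ with $F$ smooth and real. Then, pointwise on $k$--forms and
with $F',F''$ evaluated at $\log r$,
\[
\Bigl|H_f-(k-n)\frac{F'}{r^2}\Bigr|
\le\frac{|F''-2F'|}{2r^2}+C\,(|F'|+|F''|),
\]
where $C$ does not depend on $F$.
\end{lemma}

\begin{proof}
By the chain rule,
\[
r^2\,i\pl\plb f=F'\,\tfrac i2\pl\plb r^2+(F''-2F')\,i\pl r\wedge\plb r .
\]
Take the commutator with $\Lambda$. The form $\frac i2\pl\plb r^2$ contributes
$k-n+O(r^2)$, by \eqref{r2}. The form $i\pl r\wedge\plb r$ contributes a map
of norm at most $\frac12|dr|^2\le\frac12+Cr^2$, by \eqref{rankone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $|k-n|\ge2$ and $f=\log r$. Lemma~\ref{levi} with $F(t)=t$ gives
\[
\pm H_f\ge\frac{|k-n|-1}{r^2}-C\ge\frac1{r^2}-C,
\]
where $\pm$ is the sign of $k-n$. Also $|df|^2\le r^{-2}+C$. So
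Lemma~\ref{DF} yields
\[
2\|v/r\|^2\le(\Delta v,v)+\|v/r\|^2+C\|v\|^2,\qquad v\in\Omega^k_0,
\]
which is \eqref{hardy}. By Proposition~\ref{criterion}, $\Delta_k$ is
essentially self--adjoint and $\Delta_k^{\cF}$ is discrete.

By \eqref{kahler}, $\Delta_k$ is the orthogonal sum of the operators
$2\Delta_{p,q,\pl}$ with $p+q=k$. Hence these are essentially self--adjoint
too, and taking closures gives the middle equality in \eqref{hodge}.
Lemma~\ref{formal} gives the other two. It also shows that the maximal and
minimal extensions of $d$ and of $\pl$ agree in total degrees $k-1$ and $k$.
As $k$ varies, this covers all degrees except $n-1$ and $n$.
\end{proof}

\begin{remark}
Essential self--adjointness does not extend to $|k-n|=1$. By
Lemma~\ref{formal} it would imply $\pl_{\max}=\pl_{\min}$ on every algebraic
curve, which is false \cite{BPS}.
\end{remark}

\section{The middle degrees}\label{sec4}

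In view of the remark, the bidegrees can no longer be treated one at a time.
We shall couple them, by showing that certain weighted norms of the
components of a form are almost convex as a function of the bidegree. We use
two more standard consequences of \eqref{kahler}, namely $[\Lambda,\Delta]=0$
and $\{\pl^t,\plb\}=\{\plb^t,\pl\}=0$.

\begin{prop}\label{middle}
Let $u$ be an $(n-1)$--form with $u,du\in L^2$ and $u=-d^tdu$. Then $u=0$.
\end{prop}

\begin{proof}
In this proof constants may depend on $u$.

\emph{1. The components of $u$.} We have $d^tu=0$ and $(\Delta+1)u=0$, so $u$
is smooth. The forms $\Lambda u$ and $\Lambda du$ are $L^2$ solutions of the
same equation, in degrees $n-3$ and $n-2$. They vanish, by the essential
self--adjointness proved in Section~\ref{sec3}. Thus
$i(\plb^t-\pl^t)u=[\Lambda,d]u=0$, and so $\pl^tu=\plb^tu=0$.

Let $u_p$ be the component of $u$ of type $(p,n-1-p)$, with $u_{-1}=u_n=0$.
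Each $u_p$ is annihilated by $\Lambda$, $\pl^t$, $\plb^t$ and $\Delta+1$. The
K\"ahler identities then give
\begin{equation}\label{comp}
\Lambda\pl u_p=\Lambda\plb u_p=0,\quad
\pl^t\plb u_p=\plb^t\pl u_p=0,\quad
\pl^t\pl u_p=\plb^t\plb u_p=-\tfrac12u_p .
\end{equation}

\emph{2. An estimate linking adjacent components.} Let
$\phi\in C_0^\infty(M)$ with $0\le\phi\le1$, and put
\[
X_p=\int_M|\pl\phi|^2|u_p|^2,\qquad X=\sum_pX_p .
\]
We claim that, with $C$ independent of $\phi$,
\begin{equation}\label{upper}
-(H_{\phi^2}u_p,u_p)\le X_{p-1}+2X_p+X_{p+1}+C(1+\sqrt X),
\qquad 0\le p\le n-1 .
\end{equation}
Identity \eqref{parts} also holds when $f$, rather than $v$, has compact
support. Use it with $f=\phi^2$ and $v=u_p$, and write
$\pl f\wedge u_p=\pl(fu_p)-f\pl u_p$, and likewise for $\plb$. By
\eqref{comp},
\begin{equation}\label{energy}
-(H_{\phi^2}u_p,u_p)=\|\phi\,\pl u_p\|^2+\|\phi\,\plb u_p\|^2+\|\phi u_p\|^2 .
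\end{equation}

For $0\le p\le n$ the sum $\pl u_{p-1}+\plb u_p$ is a component of $du$, so
its norm is at most $\|du\|$. We estimate the difference
$y=\pl u_{p-1}-\plb u_p$. Let $a=\pl\phi\wedge{}$ and $b=\plb\phi\wedge{}$.
Pairing
\[
\phi^2y=\pl(\phi^2u_{p-1})-\plb(\phi^2u_p)-2\phi\,(au_{p-1}-bu_p)
\]
with $y$ and using \eqref{comp}, we get
\begin{equation}\label{cacc}
\|\phi y\|^2=-\tfrac12\|\phi u_{p-1}\|^2-\tfrac12\|\phi u_p\|^2
 -2(u_{p-1},\phi\,a^*y)+2(u_p,\phi\,b^*y).
\end{equation}
Now $\Lambda y=0$, and hence $Ly=0$, because $[L,\Lambda]=0$ in degree $n$.
Therefore $\langle[iab,\Lambda]y,y\rangle=0$ pointwise, which by
\eqref{rankone} means $|a^*y|=|by|$. Consequently
\[
|a^*y|^2+|b^*y|^2=|by|^2+|b^*y|^2=|\pl\phi|^2|y|^2 .
\]
So \eqref{cacc} and the Cauchy--Schwarz inequality give
$\|\phi y\|\le2(X_{p-1}+X_p)^{1/2}$. Combining the bounds for the sum and the
difference, we obtain
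\[
\|\phi\,\pl u_{p-1}\|,\ \|\phi\,\plb u_p\|
\le(X_{p-1}+X_p)^{1/2}+\tfrac12\|du\|,\qquad 0\le p\le n .
\]
Inserting this in \eqref{energy} proves \eqref{upper}. We also note that
pairing $u=-d^tdu$ with $\phi u$ gives
\begin{equation}\label{green}
\int_M\phi\,(|u|^2+|du|^2)=-(du,d\phi\wedge u).
\end{equation}

\emph{3. Choice of $\phi$.} Let $m=2n^2$ and $\ell(x)=\log(1+e^x)$. For $T>0$
and $t\le0$ put
\[
\Phi(t)=\Bigl(\frac{\ell((t+T)/m)}{\ell(T/m)}\Bigr)^{m},\qquad
\sigma(t)=\frac{\Phi'(t)}{\Phi(t)}=\frac{\ell'}{\ell}\Bigl(\frac{t+T}m\Bigr),
\qquad \phi_T=\Phi(\log r).
\]
From $\ell'=1-e^{-\ell}$ we get $0<\ell'\le\min(1,\ell)$ and
$0\le\ell\ell''\le(\ell')^2$. Hence
\begin{equation}\label{sigma}
0<\Phi\le1,\qquad 0<\sigma\le1,\qquad -\sigma^2/m\le\sigma'\le0 .
\end{equation}
As $T\to\infty$ we have $\phi_T\to1$ and $d\phi_T\to0$, uniformly on compact
subsets of $M$.

Although $\phi_T$ need not have compact support, \eqref{upper} and
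\eqref{green} hold for $\phi=\phi_T$. To see this, fix $T$ and apply them to
$\phi=\theta(r/\eps)\phi_T$. By \eqref{sigma} and $\ell(x)\le e^x$, this
function and its first two derivatives with respect to $\log r$ are $O(r)$,
uniformly in $\eps$. So $d\phi$ and, by Lemma~\ref{levi}, $H_{\phi^2}$ are
bounded uniformly in $\eps$. We may thus let $\eps\to0$ by dominated
convergence.

\emph{4. Convexity.} From now on $\phi=\phi_T$, and constants are independent
of $T$. For $F=\Phi^2$ we have $F'=2\sigma F$ and
$F''=(4\sigma^2+2\sigma')F$, so by \eqref{sigma}
\[
(4-n^{-2})\,\sigma^2F\le F''\le2F'\le4 .
\]
Also $|\pl\phi|^2=\sigma^2F|dr|^2/(2r^2)\le\sigma^2F/(2r^2)+C$. On
$(n-1)$--forms Lemma~\ref{levi} therefore gives
\[
-H_{\phi^2}\ge\frac{F'}{r^2}-\frac{2F'-F''}{2r^2}-C
=\frac{F''}{2r^2}-C\ge(4-n^{-2})|\pl\phi|^2-C' .
\]
Together with \eqref{upper} this yields
\[
2X_p-X_{p-1}-X_{p+1}\le n^{-2}X_p+C(1+\sqrt X),\qquad 0\le p\le n-1 .
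\]
Multiply by $c_p=(p+1)(n-p)\in(0,n^2]$ and sum over $p$. We have
$2c_p-c_{p-1}-c_{p+1}=2$, and both $c_p$ and $X_p$ vanish for $p=-1$ and
$p=n$. The result is
\[
2X\le X+C(1+\sqrt X).
\]
Since $X$ is finite for each $T$, it is bounded independently of $T$.

Thus $d\phi_T\wedge u$ is bounded in $L^2$. It tends to zero on compact sets
as $T\to\infty$, hence weakly in $L^2$. Now \eqref{green} gives
$\|u\|^2+\|du\|^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
By Proposition~\ref{middle}, no nonzero element of $\dom(d_{n-1,\max})$ is
graph orthogonal to $\Omega_0^{n-1}$. So $d_{n-1,\max}=d_{n-1,\min}$. Taking
adjoints and conjugating with the Hodge star gives $d_{n,\max}=d_{n,\min}$.
The other degrees are covered by Theorem~\ref{main}.

For the second assertion it suffices, by Theorem~\ref{main} and the Hodge
star, to treat $k=n-1$. We now know that $d^t_{\min}=(d_{\min})^*$. Hence
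$d_{k-1,\min}d^t_{k-1,\min}+d^t_{k,\min}d_{k,\min}$ is the Laplacian of a
Hilbert complex \cite{BL1}. It is the self--adjoint operator associated with
the closed form $\|du\|^2+\|d^tu\|^2$ on
$\dom(d_{k,\max})\cap\dom(d^t_{k-1,\max})$. To identify it with
$\Delta_k^{\cF}$ we must show that $\Omega_0^k$ is dense in this space. If
$u$ is orthogonal to $\Omega_0^k$ there, then $(\Delta+1)u=0$. So $d^tu$ is
an $L^2$ solution of the same equation in degree $n-2$, and vanishes. Thus
$u=-d^tdu$, and $u=0$ by Proposition~\ref{middle}.

Finally, Lemma~\ref{levi} with $F(t)=e^t$ gives $-H_r\ge 1/(2r)-C$ in degree
$n-1$. By Lemma~\ref{DF},
\[
\|r^{-1/2}v\|^2\le(\Delta v,v)+C\|v\|^2,\qquad v\in\Omega_0^{n-1}.
\]
This can replace \eqref{hardy} in the last paragraph of the proof of
Proposition~\ref{criterion}, so $\Delta^{\cF}_{n-1}$ is discrete.
\end{proof}

\end{document}
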